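\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\im}{{\rm i}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}
\title{On the capture of slow ground states by a weak potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cuccagna and Maeda proved that a ground state of the nonlinear Schr\"odinger equation in $\R^3$ escapes from a potential if it is very fast or stays far away. We treat the opposite case, in which a slow ground state falls into the potential. For analytic nonlinearities and weak, rapidly decaying attractive potentials, we prove that it radiates and remains trapped for all later times. Thus the critical velocity for capture is positive. No symmetry, genericity or Fermi golden rule is assumed.
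\end{abstract}

\section{Introduction}

We study, for small $\ep>0$, the equation
\begin{equation}\label{NLS}
\im u_t=-\Delta u+\ep V(x)u+\beta(|u|^2)u,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
We fix $\omega=\kappa^2$ with $\kappa>0$ and make the following assumptions.
\begin{itemize}
\item[(H1)] $\beta\in C^\infty(\R,\R)$, $\beta(0)=0$, and for some $p<5$ we have $|\frac{d^k}{ds^k}\beta(s^2)|\le C_ks^{p-k-1}$ for $s\ge1$ and $k\ge0$.
\item[(H2)] For $\omega'$ near $\omega$, the equation $-\Delta u+\omega'u+\beta(u^2)u=0$ has a $C^1$ family of positive radial solutions $\phi_{\omega'}\in H^2$, and $\frac d{d\omega}\|\phi_\omega\|_2^2>0$. We set $\phi=\phi_\omega$.
\item[(H3)] The operator $-\Delta+\omega+\beta(\phi^2)+2\beta'(\phi^2)\phi^2$ has exactly one negative eigenvalue, and its kernel is spanned by the $\partial_j\phi$.
\item[(H4)] $\beta$ is real analytic near $[0,\max\phi^2]$.
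\item[(H5)] $V\in C^1(\R^3,\R)$, $|V|+|\nabla V|\le Ce^{-3\kappa|x|}$, and $\int Ve^{2\kappa e\cdot x}dx<0$ for every unit vector $e$.
\end{itemize}
(H2)--(H3) are Weinstein's conditions for orbital stability \cite{W}. By \cite{KOPV,LRN}, (H1)--(H4) hold for $\omega$ slightly below $3/16$ if $\beta(s)=-s+s^2$ on $[0,2]$ and $\beta$ is continued as in (H1). (H5) says that $V$ attracts from far away. It holds for Gaussian wells and for every nonzero $V\le0$ in $C_c^1$.

Solutions starting $H^1$--close to a translate of $\phi$ are global. They stay close to $e^{\im\vartheta}\phi(\cdot-y(t))$, for some phase $\vartheta$ and a well defined center $y(t)$, and they have a radiation field $u_+=\text{w-}\lim_{t\to+\infty}e^{-\im t\Delta}u(t)$. See Sect.~\ref{sec:ansatz}.

\begin{theorem}\label{thm1}
Assume (H1)--(H5). There is $\ep_0>0$ such that for all $\ep\in(0,\ep_0)$ and $R>0$ there exist $\delta>0$ and $R_*<\infty$ with the following property. Let $u$ solve \eqref{NLS}, with
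\[
\|u(0)-e^{\im\vartheta_0}\phi(\cdot-y_0)\|_{H^1}\le\delta,\qquad |y_0|\ge1/\delta .
\]
If $|y(t_1)|\le R$ for some $t_1>0$, then
\begin{equation}\label{capture}
|y(t)|\le R_*\ \text{ for all }t\ge t_1,\qquad \|u_+\|_2\ge\delta .
\end{equation}
\end{theorem}

In particular, ground states sent in from infinity are captured.

\begin{theorem}\label{thm2}
Assume (H1)--(H5). For $\ep$ small and $R>0$ there exist $v_c,\delta,R_*>0$ such that the following holds. Let $0<|v|<v_c$ and $|x_0|\le R$, and let $L$ be sufficiently large, depending on $v$. Then the solution with
\[
u(0)=e^{\frac\im2v\cdot x}\phi(x-x_0+Lv/|v|)
\]
satisfies \eqref{capture} for some $t_1$. So does every solution starting in a small $H^1$ neighborhood of $u(0)$.
\end{theorem}

In \cite{CM0,CM} Cuccagna and Maeda describe the dynamics for all times when the interaction is weak, that is, when the ground state is very fast or never approaches the potential. Under spectral hypotheses and a Fermi golden rule, it escapes. Other regimes of escape are treated in \cite{P,DSY,NR}, and \cite{HMZ} describes the splitting of a fast soliton. For a slow ground state, Newton's equation is known to be a good approximation for long times \cite{FGJS,HZ}. Bambusi and Maspero \cite{BM} prove for \eqref{NLS} that the mechanical energy is almost conserved up to times $\ep^{-r}$, for every $r$. The stabilization results \cite{GS,DP} concern solitons which start close to rest in the well.

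Newton's equation cannot capture an open set of incoming orbits. Nevertheless, capture below a critical velocity has long been observed numerically and explained by reduced models, see \cite{CaM,GHW}. To our knowledge it had not been proved for any nonlinear Schr\"odinger equation. The obstacle is that one needs a \emph{lower} bound on a radiation which is expected to be smaller than every power of $\ep$. Notice that $-\Delta+\ep V$ has no eigenvalue, and that we assume nothing on internal modes, embedded eigenvalues or resonances. On the other hand, $v_c$ is obtained by compactness, so we have no lower bound for it. We also do not identify the final state of the trapped ground state.

The proof does not compute the radiation. If Theorem \ref{thm1} fails, there is a solution which arrives from infinity with zero speed and never radiates (Sect.~\ref{sec:red}). In the remote past it is analytic in time, up to exponentially small errors (Sect.~\ref{sec:slow}). We deduce that it decays in space at every rate less than $\kappa$ (Sect.~\ref{sec:decay}). The absence of radiation can then be continued analytically from real momenta to the imaginary momentum $\im\kappa$. As $\ep\to0$, this forces $e^{\kappa e\cdot Y}$ to be a polynomial in time for every unit vector $e$, where $Y$ is the limit trajectory. This is impossible unless $Y$ is constant (Sect.~\ref{sec:proof}).

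Several tools are borrowed. The iteration in Sect.~\ref{sec:slow} is Neishtadt's \cite{N}. The joint use of the forward and backward Duhamel formulas follows Tao \cite{T}, and their splitting by the direction of the momentum follows Kenig, Ponce and Vega \cite{KPV}. Reading inelasticity from exponential tails is in the spirit of Martel and Merle \cite{MM}.

We close with some notation. We set $\la u,v\ra=\Re\int u\bar v$, $\la x\ra=(1+|x|^2)^{1/2}$, $\hat y=y/|y|$ and $g^y=g(\cdot-y)$. Constants $C,c>0$, and those in $\lesssim$, $\sim$ and $O(\cdot)$, are independent of $\ep$ and of the solution. Constants $C_U,c_U>0$ may depend on both. For the local theory and for uniqueness in $L^\infty_tH^1$ we refer to \cite{Caz}.

\section{The Ansatz}\label{sec:ansatz}

Set $f(u)=\beta(|u|^2)u$ and $B(s)=\int_0^s\beta$, and let
\begin{gather*}
M(u)=\tfrac12\|u\|_2^2,\qquad P(u)=\tfrac12\la-\im\nabla u,u\ra,\\
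S_0(u)=\tfrac12\int\big(|\nabla u|^2+\omega|u|^2+B(|u|^2)\big),\qquad S(u)=S_0(u)+\tfrac\ep2\int V|u|^2 .
\end{gather*}
Then $\tilde u=e^{-\im\omega t}u$ solves $\im\tilde u_t=S'(\tilde u)$. The quantities $M$ and $S$ are conserved, and $\dot P=-\frac\ep2\int\nabla V|u|^2$.

It is classical that $\phi\sim|x|^{-1}e^{-\kappa|x|}$ and $\partial_{|x|}\phi/\phi\to-\kappa$ at infinity. Hence $|\nabla\phi|\lesssim\phi$ and $\phi^y(x)\lesssim\la x\ra e^{\kappa|x|}\phi(y)$. By (H5) and dominated convergence, $\mathcal V(y):=\frac12\int V(\phi^y)^2$ satisfies
\begin{equation}\label{attr}
\hat y\cdot\nabla\mathcal V(y)\ge c\,\phi(y)^2\quad\text{for $|y|$ large.}
\end{equation}
The natural speed of a ground state at $y$ is
\[
\mu=\mu(y):=\sqrt\ep\,\phi(y).
\]

\subsection{Linearized operator and modulation}

Let $\mathcal L=S_0''(\phi)$. Set $k_j=-\partial_j\phi$ and $\eta_j=\frac\im2x_j\phi$ for $j\le3$, and set $k_4=\im\phi$ and $\eta_4=\partial_\omega\phi$. Then
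\begin{equation}\label{ker}
\mathcal Lk_j=0,\quad \mathcal L\eta_j=\im k_j,\quad \la\im k_j,\eta_l\ra=c_j\delta_{jl},\quad \la\im k_j,k_l\ra=\la\im\eta_j,\eta_l\ra=0,
\end{equation}
with $c_1=c_2=c_3=\frac14\|\phi\|_2^2$ and $c_4<0$. Let $\mathcal Z$ be the orthogonal complement of the $\im k_j$ and $\im\eta_j$. By \cite{W}, $\la\mathcal Lr,r\ra\ge c\|r\|_{H^1}^2$ on $\mathcal Z$. Near the orbit of $\phi$ the implicit function theorem gives
\begin{equation}\label{ans}
\tilde u=e^{\im\vartheta}(\phi+b\cdot\eta+r)^y,\qquad b\in\R^4,\quad r\in\mathcal Z,
\end{equation}
where $\tau=(y,\vartheta)$ and $b$ are $C^1$ in time. We set
\[
\varrho=|b|+\|r\|_{H^1},\qquad d=|M(u)-M(\phi)|+|S(u)-S_0(\phi)|.
\]

\begin{lemma}\label{lem:mod}
If $\ep$ and $\varrho(0)$ are small, then \eqref{ans} holds for all times, and
\begin{gather}
\varrho^2\lesssim\mu^2+d,\qquad |b_4|\lesssim\varrho^2+d,\label{stab}\\
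|\dot\tau-b|\lesssim\varrho^2+\ep(\phi(y)+\varrho),\qquad|\dot b|\lesssim\varrho^2+\mu^2.\label{mod}
\end{gather}
\end{lemma}
\begin{proof}
We have $M(u)-M(\phi)=-c_4b_4+O(\varrho^2)$, $\ep\int|V||u|^2\lesssim\mu^2+\ep\varrho^2$ and
\[
S_0(u)-S_0(\phi)=\tfrac12\sum c_jb_j^2+\tfrac12\la\mathcal Lr,r\ra+O(\varrho^3).
\]
This gives \eqref{stab}, and global existence follows by continuity. In the moving frame the equation reads, in $H^{-1}$,
\[
\im(\dot\tau-b)\cdot k+\im\dot b\cdot\eta+\im\dot r=\mathcal Lr+\ep V(\cdot+y)(\phi+b\cdot\eta+r)+O(\varrho^2+|\dot\tau|\varrho).
\]
Pairing it with $\eta_j$ and with $k_j$ gives \eqref{mod}.
\end{proof}

\subsection{Equations for the center and the radiation}

Set $\mathsf v=P(u)/c_1=(b_1,b_2,b_3)+O(\varrho^2)$ and $q=\hat y\cdot\mathsf v$. Whenever $\varrho\le K\mu$ we have, with constants depending on $K$,
\begin{equation}\label{newton}
\dot y=\mathsf v+O(\sqrt\ep\mu),\quad c_1\dot{\mathsf v}=-\ep\nabla\mathcal V(y)+O(\sqrt\ep\mu^2),\quad|\mathsf v|\lesssim\mu,\quad|\dot\mu|\lesssim\mu^2 .
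\end{equation}

\begin{lemma}\label{lem:fall}
For each $K$ there are $a\in(0,1)$ and $R_K$ such that the following holds for $\ep$ small. If $\varrho\le K\mu$ and $|y|\ge R_K$, then $\frac d{dt}(q+a\mu)\le-a\mu^2$. If also $q+a\mu\le0$, then $\frac d{dt}|y|\le-a\mu/2$.
\end{lemma}
\begin{proof}
By \eqref{attr} and \eqref{newton}, $\dot q\le-c\mu^2+C_K(|y|^{-1}+\sqrt\ep)\mu^2$. Moreover $|\dot\mu|\le C_K\mu^2$ and $\frac d{dt}|y|\le q+C_K\sqrt\ep\mu$.
\end{proof}

The function $F=\ep Vu+f(u)$ is bounded in $L^1$. So, for $\varphi$ Schwartz, the dispersive estimate gives
\begin{equation}\label{disp}
\Big|\frac d{dt}\la u(t),e^{\im t\Delta}\varphi\ra\Big|\le C_\varphi\la t\ra^{-3/2}.
\end{equation}
Hence the weak limits $u_\pm$ of $e^{-\im t\Delta}u(t)$ as $t\to\pm\infty$ exist. Since $\|e^{\im t\Delta}\varphi\|_\infty\to0$, \eqref{ans} also gives
\begin{equation}\label{small}
|\la u(t),e^{\im t\Delta}\varphi\ra|\le C_\varphi(\varrho(t)+\la t\ra^{-3/2}).
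\end{equation}

\section{Reduction to a threshold solution}\label{sec:red}

Let $K_0$ be a large constant, determined by \eqref{stab}, and let $R_0=R_{K_0}$. A \emph{threshold solution} is a solution $U$ on $\R$ of the form \eqref{ans} such that
\[
\varrho\le K_0\mu\ \text{ and }\ |b_4|\le K_0\mu^2\ \text{ for all }t,\qquad |y(t)|\ge R_0\ \text{ for }t\le0 .
\]

\begin{proposition}\label{prop:main}
For $\ep$ small, every threshold solution has $U_+\ne0$.
\end{proposition}

\subsection{Proof that Proposition \ref{prop:main} implies Theorem \ref{thm1}}

We may assume $R\ge R_0$. Suppose that $u_n$ violates the statement with $\delta=1/n$ and $R_*=n$. Then $d(u_n)\to0$. Translate time so that $t=0$ is the first time at which $|y_n|=R$. Since $\dot y_n$ is bounded, the initial times tend to $-\infty$.

After a constant change of phase and along a subsequence, $(\tau_n,b_n)$ converges locally uniformly, and $u_n(t)\rightharpoonup U(t)$ for every $t$, where $U$ solves \eqref{NLS}. By \eqref{stab} and lower semicontinuity, $U$ is a threshold solution.

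Along a further subsequence, either $\|(u_n)_+\|_2\to0$, or $|y_n(s_n)|\to\infty$ for some $s_n\ge0$. In the second case $s_n\to\infty$, and $\varrho_n(s_n)\to0$ by \eqref{stab}. In both cases \eqref{disp} and \eqref{small} give $|\la U(t),e^{\im t\Delta}\varphi\ra|\le C_\varphi t^{-1/2}$ for $t\ge1$. So $U_+=0$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm2}}

By Theorem \ref{thm1} and the continuity of the flow, it suffices to show that $y(t)$ enters a ball of radius independent of $v$, $x_0$ and $L$.

The function $u^v=e^{-\im(v\cdot x/2+|v|^2t/4)}u(t,x+vt)$ solves \eqref{NLS} with potential $V(\cdot+vt)$, and $u^v(0)$ is a translate of $\phi$. Decompose $u^v$ as in \eqref{ans}, with center $y^v-vt$ and size $\varrho^v$. Then $|y^v-y|\le1$, so $\mu(y^v)\sim\mu(y)$. We have $M(u^v)=M(\phi)$ and $S_0(u^v)=S_0(u)-v\cdot P(u)+\frac14|v|^2M(u)$. So the proof of Lemma \ref{lem:mod} gives
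\[
\varrho^v(t)^2\lesssim\mu(t)^2+\mu(0)^2+|v|\int_0^t\big(\mu^2+\ep(\varrho^v)^2\big)ds,\qquad|\dot y^v-v|\lesssim\varrho^v+\mu .
\]
Fix a large $C_1$ and then a small $\alpha$, and take $L$ so large that $\mu(0)<\alpha|v|$. Consider the maximal time interval on which
\[
\mu\le\alpha|v|,\qquad\varrho^v\le C_1\mu,\qquad|y^v(t)-y^v(0)-vt|\le1 .
\]
For $v$ small we have $|y^v|\gg R$ on this interval. So $y^v$ is nearly opposite to $v$, and $\frac d{dt}\mu(y^v)\ge c|v|\mu$. Therefore $|v|\int_0^t\mu^2\lesssim\mu(t)^2$ and $\int_0^t\mu\lesssim\alpha$. For $\alpha$ and $\ep$ small this improves the last two bounds, so the interval ends when $\mu=\alpha|v|$.

At that time $|\mathsf v-v|\lesssim\int\mu^2\lesssim\alpha^2|v|$, and hence $q+\mu<0$. Since $d\lesssim|v|^2$, we have $\varrho\le K\mu$ with $K=K(\alpha)$ as long as $\mu\ge\alpha|v|/2$. By Lemma \ref{lem:fall}, $|y|$ now decreases until it reaches $R_K$. \qed

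\subsection{First properties of threshold solutions}

From now on $U$ is a threshold solution with $U_+=0$, and $F=\ep VU+f(U)$. By Lemma \ref{lem:fall}, $\int_{-\infty}^0\mu^2<\infty$. Since $|\dot\mu|\lesssim\mu^2$, both $\mu$ and $q$ tend to $0$ as $t\to-\infty$. So $q+a\mu<0$ until $|y|$ reaches $R_0$, which happens in finite time. We normalize $|y(0)|=R_0$ and $\vartheta(0)=0$. Then, enlarging $R_0$ if needed, \eqref{mod} and \eqref{newton} give
\begin{gather}
\tfrac d{dt}|y|\le-a\mu/2,\qquad\mu\sim(\ep^{-1/2}+|t|)^{-1}\qquad\text{for }t\le0,\label{past}\\
|y|\le\Lambda_0(t)+C,\qquad|\dot y|\lesssim\mu,\qquad|\dot\vartheta|\lesssim\sqrt\ep\mu\qquad\text{for all }t,\label{all}
\end{gather}
where $\Lambda_0(t)=\kappa^{-1}\log\la\sqrt\ep t\ra$. By \eqref{small}, $U_-=0$ as well. Therefore
\begin{equation}\label{duh}
U(t)=-\im\int_{-\infty}^te^{\im(t-s)\Delta}F(s)ds=\im\int_t^\infty e^{\im(t-s)\Delta}F(s)ds .
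\end{equation}

\begin{lemma}\label{lem:hold}
We have $\sup_t\|U(t)\|_{C^{1/4}}\lesssim1$. In particular $|f(U)|\lesssim|U|^3$.
\end{lemma}
\begin{proof}
We may assume $p\ge4$. Set $m=12/(7-p)\in[4,6)$. For $|h|\le1$ let $g=U(\cdot,\cdot+h)-U$ and $N=\|g\|_{L^\infty_tL^m}<\infty$. The function $|V|+|U|^2+|U|^{p-1}$ is bounded in $L^1\cap L^{m/(m-2)}$. So the source of $g$ is $O(N+|h|)$ in $L^1\cap L^{m'}$.

Split the first integral in \eqref{duh} at time $t-t_*$. Since $3(\frac12-\frac1m)<1$, the recent part has $L^m$ norm at most $\frac12(N+|h|)$ for a fixed small $t_*$. The remote part is $O(N+|h|)$ in $L^\infty$. It equals $e^{\im t_*\Delta}g(t-t_*)$, so it is $O(|h|)$ in $L^2$. Thus $N\lesssim|h|+|h|^{2/m}(N+|h|)^{1-2/m}$, which gives $N\lesssim|h|$. So $U$ is bounded in $W^{1,m}\subset C^{1/4}$.
\end{proof}

If $g$ is bounded in $C^{1/4}$, then
\begin{equation}\label{int}
\|g\|_{L^\infty(\mathbb B)}\lesssim\|g\|_{L^2(\mathbb B)}^{1/7}\quad\text{for every unit ball }\mathbb B .
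\end{equation}

\section{Change of coordinate far from the potential}\label{sec:slow}

In this section we identify $\C=\R^2$ and complexify. The pairing $\la\cdot,\cdot\ra$ is extended bilinearly, and $\im$ is a real $2\times2$ matrix.

The functions $\phi$ and $\partial_\omega\phi$ extend holomorphically to a tube around $\R^3$. They decay exponentially there, and $|\phi(x)|\lesssim\phi(\Re x)$. For bounded $x$ the extension comes from analytic elliptic regularity. For large $x$ it comes from Cauchy's theorem for the radial ODE.

Given $y_0\in\R^3$, set $\mu_0=\mu(y_0)$. For a small fixed $r_0$ consider the complex domains
\[
D_s=\{|y-y_0|<sr_0,\ |b|<sK_0\mu_0\},\qquad s\le4 .
\]
Let $H^j_*$ be $H^j$ with a smoothed version of the weight $e^{c_0(|x|-|y_0|)_+}$, where $c_0$ is small. Set $\Phi(y,b)=(\phi+b\cdot\eta)^y$ and $z=(\tau,b)$.

\begin{lemma}\label{lem:slow}
There is $c_*>0$ such that the following holds for $\ep$ small and every $n\ge1$. There exist real analytic maps $\psi(y,b)\in\mathcal Z^y$ and $X(y,b)=(X_\tau,X_b)\in\R^8$, which are holomorphic on $D_2$ whenever $n\mu_0\le c_*$, such that $\Psi(z)=e^{\im\vartheta}(\Phi+\psi)$ satisfies, on $D_2$ and for real $\vartheta$,
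\begin{gather*}
\im\,D_z\Psi\,X=S'(\Psi)+\mathcal R,\qquad\|\mathcal R\|_{H^2}\le2^{-n}\mu_0^2,\\
\|\psi\|_{H^2_*}\lesssim\sqrt\ep\mu_0,\qquad|X_\tau|\lesssim\mu_0,\qquad|X_b|\lesssim\mu_0^2 .
\end{gather*}
\end{lemma}
\begin{proof}
Write $X_\tau=(X_y,X_\vartheta)$ and $\partial_X=X_y\cdot\partial_y+X_b\cdot\partial_b$. For small $g\in H^2_*$ consider the equation
\begin{equation}\label{ift}
S'(\Phi+\psi)+X_\vartheta(\Phi+\psi)-\im\,\partial_X\Phi=g,\qquad\psi\in\mathcal Z^y .
\end{equation}
At $\ep=0$, $b=0$, $y=y_0=0$ its linearization is $(\psi,X)\mapsto\mathcal L\psi-\im X_\tau\cdot k-\im X_b\cdot\eta$. By \eqref{ker} this is an isomorphism $(H^2\cap\mathcal Z)\times\R^8\to L^2$. Conjugation by the weight is an $O(c_0)$ perturbation, uniformly in $y_0$. So by (H4), equation \eqref{ift} has a unique small solution $(\psi,X)[g]\in H^2_*\times\C^8$ for $(y,b)\in D_4$. It is holomorphic in $(y,b,g)$ and uniformly Lipschitz in $g$.

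We have $S'(\Phi)=\im\,b\cdot k^y+O(\sqrt\ep\mu_0)$ in $H^0_*$. So $\psi[0]=O(\sqrt\ep\mu_0)$ and $X_\tau[0]=b+O(\sqrt\ep\mu_0)$. If $\|g\|_{H^2_*}\le\mu_0^2$, then pairing \eqref{ift} with $k_j^y$ gives $X_b=O(\mu_0^2)$. Here we use \eqref{ker}, $\la\phi,k_j\ra=0$ and $\la\ep V\phi^y,k_j^y\ra=O(\mu_0^2)$.

Now set $g_0=0$, $(\psi_j,X_j)=(\psi,X)[g_j]$ and $g_{j+1}=\im\,\partial_{X_j}\psi_j$. We measure $g_j$ by its supremum in $H^2_*$ over $D_{3-j/(n+1)}$. Suppose $\|g_l\|\le\mu_0^2$ for $l\le j$. Then $\psi_l-\psi_0=O(\mu_0^2)$, and $\psi_0$ is holomorphic on $D_4$. Cauchy's inequalities give, on the next domain,
\[
\|\partial_y\psi_l\|+\mu_0\|\partial_b\psi_l\|\lesssim(\sqrt\ep+n\mu_0)\mu_0 .
\]
Hence $\|g_{j+1}\|\le C(\sqrt\ep+c_*)\mu_0^2\le\mu_0^2$. Similarly, the identity
\[
g_{j+1}-g_j=\im\,\partial_{X_j}(\psi_j-\psi_{j-1})+\im\,\partial_{X_j-X_{j-1}}\psi_{j-1}
\]
gives $\|g_{j+1}-g_j\|\le C(\sqrt\ep+c_*)\|g_j-g_{j-1}\|\le\frac12\|g_j-g_{j-1}\|$.

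We take $(\psi,X)=(\psi_n,X_n)$, so that $\mathcal R=e^{\im\vartheta}(g_{n+1}-g_n)$. By uniqueness in \eqref{ift}, these maps do not depend on $y_0$.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $z(t)$ be the parameters of $U$ in \eqref{ans}. If $t_0\le-1$ and $n\mu(y(t_0))\le c_*$, then
\[
\|\tilde U(t)-\Psi(z(t))\|_{H^1}+|\dot z-X(z)|\lesssim2^{-n}\qquad\text{for }t\le t_0 .
\]
\end{lemma}
\begin{proof}
Set $w=\tilde U-\Psi(z)\in e^{\im\vartheta}\mathcal Z^y$, and write $\|w\|$ for its $H^1$ norm. Then $\|w\|\lesssim\mu$. Set
\[
\mathbf m=\dot z-X,\qquad\rho=2^{-n}\mu^2,\qquad\mathcal D=D_z\Psi\,\mathbf m-\im\mathcal R,\qquad N=f(\Psi+w)-f(\Psi)-f'(\Psi)w .
\]
We have $\|N\|_{H^{-1}}\lesssim\|w\|^2$ and
\begin{equation}\label{weq}
\im\dot w=S''(\Psi)w+N-\im\mathcal D,\qquad S'(\Psi)=\im(\dot\Psi-\mathcal D).
\end{equation}
Pair the first equation with $e^{\im\vartheta}k_j^y$ and $e^{\im\vartheta}\eta_j^y$. Using \eqref{ker}, $\partial_b\psi\in\mathcal Z^y$, $|\dot\tau|\lesssim\mu$ and $\|\ep Vk^y\|_2\lesssim\sqrt\ep\mu$, we get
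\begin{equation}\label{mm}
|\mathbf m_b|\lesssim\mu\|w\|+\rho,\qquad|\mathbf m_\tau|\lesssim\sqrt\ep\|w\|+\rho .
\end{equation}
Consider
\[
\mathcal F=S(\tilde U)-S(\Psi)-\la S'(\Psi),w\ra-\mathsf v\cdot P(w)\sim\|w\|^2 .
\]
By \eqref{weq} and the conservation of $S$, the first three terms have time derivative $\la\dot\Psi,N\ra-\la\mathcal D,S''(\Psi)w+N\ra$. Translation invariance gives $\la f(\Psi+w)-f(\Psi),\nabla w\ra=-\la N,\nabla\Psi\ra$. Therefore
\begin{align*}
\dot{\mathcal F}={}&\la\dot\Psi+\mathsf v\cdot\nabla\Psi,N\ra-\la\mathcal D,S''(\Psi)w+N\ra-\dot{\mathsf v}\cdot P(w)\\
&+\tfrac\ep2\,\mathsf v\cdot\!\int\nabla V|w|^2+O(\mu\|w\|\|\mathcal D\|_2).
\end{align*}
These computations are valid in $H^1$, because $\mathcal F$ involves $\tilde U$ only through $S(U)$, $P(U)$ and pairings with $H^1$ functions.

By \eqref{mod}, \eqref{newton}, \eqref{all} and Cauchy's inequalities for $\psi$, we have $\|\dot\Psi+\mathsf v\cdot\nabla\Psi\|_{H^1}\lesssim\sqrt\ep\mu$. By \eqref{ker} and the orthogonality conditions,
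\[
|\la\partial_\tau\Psi,S''(\Psi)w\ra|\lesssim\mu\|w\|,\qquad|\la\partial_b\Psi,S''(\Psi)w\ra|\lesssim\sqrt\ep\|w\| .
\]
Together with \eqref{mm} and $\|w\|\lesssim\mu\lesssim\sqrt\ep$, this yields $|\dot{\mathcal F}|\lesssim\sqrt\ep\mu\|w\|^2+\rho\|w\|$.

By \eqref{past}, $\mu\lesssim1/|t|$. So for $\ep$ small we obtain $\frac d{dt}(|t|\mathcal F)^{1/2}\lesssim2^{-n}|t|^{-3/2}$. Since $|t|\mathcal F\to0$ as $t\to-\infty$, integration gives $\|w\|\lesssim2^{-n}$. The bound on $\mathbf m$ follows from \eqref{mm}.
\end{proof}

\begin{proposition}\label{prop:an}
There is $c>0$ such that, for all large $T$ and all $L>0$,
\begin{equation}\label{tail}
\|U(-T)\|_{L^2(|x|\ge L)}\le e^{-cT}+T^Ce^{-cL}.
\end{equation}
Moreover, on the interval $|t+T|\le cT$ there is a function $F_T$ with
\begin{equation}\label{an}
\|e^{-\im\omega t}F(t)-F_T(t)\|_2\le e^{-cT},\qquad\|\partial_t^jF_T(t)\|_2\le Cj!\,(cT)^{-j}\ \text{ for all }j.
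\end{equation}
\end{proposition}
\begin{proof}
By \eqref{past} we can apply Lemma \ref{lem:energy} with $t_0=-T/2$ and $n\sim T$. Take $y_0=y(-T)$, so that $\mu_0\sim1/T$. The weighted bound on $\psi$ and \eqref{all} give \eqref{tail}.

In the variables $(\tau,b/\mu_0)$, the field $X$ and its derivative are $O(\mu_0)$ on $D_{3/2}$. So the solution of $\dot z_T=X(z_T)$ with $z_T(-T)=z(-T)$ is holomorphic in a complex disc $|t+T|\le cT$. There it stays in $D_{3/2}$, and $\Im\vartheta$ is bounded. For real $t$, Gronwall's inequality gives $|z-z_T|\lesssim T^22^{-n}$. Now take $F_T=\ep V\Psi(z_T)+f(\Psi(z_T))$ and apply Cauchy's inequalities.
\end{proof}

\section{Decay in space}\label{sec:decay}

Let $x_1$ be the coordinate along an arbitrary unit vector, and write $x=(x_1,x')$. We consider the property
\begin{equation}
\sup_{t\in\R}\|e^{\gamma(x_1-\nu|t|)}U(t)\|_2<\infty.\tag{$Q_{\gamma,\nu}$}
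\end{equation}
We first obtain it for small $\gamma$, then for every $\gamma<\kappa$, and finally in a form which is uniform in $\ep$.

\begin{lemma}\label{lem:first}
For every $\nu>0$ there is $\gamma>0$ such that $(Q_{\gamma,\nu})$ holds.
\end{lemma}
\begin{proof}
Let $\chi(\xi)=\pi^{-1/2}\int_{-\infty}^\xi e^{-s^2}ds$. For $\ell>0$ and $v\in\R$ set $\Pi_\pm=\chi(\pm\ell(-\im\partial_1-v/2))$, so that $\Pi_++\Pi_-=1$. Let $T(h)=\Pi_\mp e^{\im h\Delta}$ for $\pm h>0$.

For $\sigma\ge0$, the operator $e^{\sigma(x_1-vh)}T(h)e^{-\sigma x_1}$ is $e^{\im h\Delta}$ times a Fourier multiplier in $\xi_1$. For $h>0$, up to a constant phase, this multiplier is
\[
\chi(-s-\im\ell\sigma)\,e^{2\sigma hs/\ell},\qquad s=\ell(\xi_1-v/2),
\]
and the case $h<0$ is symmetric. Since $|\chi(-s-\im\alpha)|\lesssim e^{\alpha^2-s_+^2}$, its supremum and its total variation are $O(e^{2\sigma^2(\ell^2+h^2/\ell^2)})$. By the Marcinkiewicz theorem and the dispersive estimate,
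\begin{equation}\label{conj}
\|e^{\sigma(x_1-vh)}T(h)e^{-\sigma x_1}\|\lesssim e^{2\sigma^2(\ell^2+h^2/\ell^2)}
\begin{cases}1&\text{on }L^2,\\ |h|^{-15/14}&\text{from }L^{7/6}\text{ to }L^7.\end{cases}
\end{equation}
We use the first bound for $|h|\le1$ and the second, which is integrable, for $|h|\ge1$. Set
\[
\mathsf N(R)=\sup_{t\ge-R}\|U(t)\|_{(L^2+L^7)(x_1\ge\sqrt{R(t+2R)})}.
\]
By \eqref{all}, $\limsup_{R\to\infty}\mathsf N(R)\lesssim\sqrt\ep$. We claim that, with $\alpha=19/20$ and for $R$ large,
\begin{equation}\label{super}
\mathsf N(R)\le C\,\mathsf N(\alpha R)^{53/49}+C_Ue^{-cR}.
\end{equation}
Times $t\le-R/2$ are covered by \eqref{tail}. Fix $t>-R/2$ and set $t'=t+2R$. Let $\lambda(s)=\frac12\sqrt{R/t'}\,(t'+s+2R)$, which is the tangent to $\sqrt{R(s+2R)}$ at $s=t$. Take $v=\dot\lambda$ and $\ell^2=t'$. By \eqref{duh},
\[
U(t)=T(t+\tfrac R2)U(-\tfrac R2)-\im\int_{-R/2}^tT(t-s)F(s)ds+\im\int_t^\infty T(t-s)F(s)ds .
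\]
Split $F(s)$, and likewise $U(-R/2)$, at $x_1=\sqrt\alpha\,\lambda(s)$.

The left parts are supported at distance at least $c\sqrt{R/t'}\,(t'+|t-s|)$ from $\lambda(s)$. Apply \eqref{conj} with $\sigma=c'\sqrt{Rt'}/(t'+|t-s|)$ and $c'$ small. It shows that they contribute $O(e^{-cR})$ in $x_1\ge\lambda(t)$.

For the right parts take $\sigma=0$. They are supported in the region which defines $\mathsf N(\alpha R)$. There $VU$ and $U(-R/2)$ are $O(e^{-cR})$. By \eqref{int}, in the same region
\[
\||U|^3\|_{L^{7/6}\cap L^2}\lesssim\||U|^2\|_{L^{7/5}\cap L^\infty}\|U\|_{L^2+L^7}\lesssim\|U\|_\infty^{4/7}\|U\|_{L^2+L^7}\lesssim\mathsf N(\alpha R)^{53/49}.
\]
This proves \eqref{super}.

Since $53/49>1/\alpha$ and $\ep$ is small, \eqref{super} gives $\mathsf N(R)\le\frac12\mathsf N(\alpha R)^{1/\alpha}+C_Ue^{-cR}$ for large $R$. By induction, $\mathsf N(R)\le e^{-c_UR}$ for large $R$. The direction is arbitrary, so \eqref{int} and \eqref{tail} give
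\[
|U(t,x)|\le C_Ue^{-c_U|x|^2/(|x|+t+1)}\ \ (t\ge0),\qquad|U(t,x)|\le C_U\la t\ra^Ce^{-c_U|x|}\ \ (t\le0).
\]
Use these bounds where $x_1\ge\nu|t|$, and the $L^2$ bound elsewhere.
\end{proof}

If $g$ is bounded in $C^{1/4}$ and $\Lambda\in\R$, then \eqref{int} gives
\begin{equation}\label{gain}
\|e^{\frac87\gamma(x_1-\Lambda)}|g|^3\|_{L^1\cap L^2}\lesssim\|e^{\gamma(x_1-\Lambda)}g\|_2^{8/7}\,\|g\|_{L^2\cap L^\infty}.
\end{equation}
We write $\widehat U(t,\zeta)$ for the Fourier transform at $(\zeta,\xi')$, where $\zeta=\xi_1+\im\sigma$. We regard it as a function of $\zeta$ with values in $L^2_{\xi'}(\R^2)$. On the line $\Im\zeta=\sigma$ it is the transform of $e^{\sigma x_1}U$. For fixed $\zeta$, its norm is controlled by two such weighted $L^2$ norms, with exponents on either side of $\sigma$.

Set $E=\zeta^2+|\xi'|^2$, so that $\Im E=2\xi_1\sigma$. We will use the formulas
\begin{align}
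\widehat U(t,\zeta)&=e^{-\im Et}\widehat U(0,\zeta)-\im\int_0^te^{-\im E(t-s)}\widehat F(s,\zeta)ds,\label{r0}\\
\widehat U(t,\zeta)&=\pm\im\int_{\pm(s-t)>0}e^{-\im E(t-s)}\widehat F(s,\zeta)ds\qquad\text{for }\pm\xi_1>\nu/2.\label{rpm}
\end{align}
Under $(Q_{\gamma,\nu})$ they hold for $0<\sigma<\gamma$. Indeed, \eqref{rpm} is Duhamel's formula with the initial time sent to $\pm\infty$.

\begin{lemma}\label{lem:second}
$(Q_{\gamma,\nu})$ holds for all $\gamma<\kappa$ and $\nu>0$.
\end{lemma}
\begin{proof}
Fix $\gamma_*<\kappa$. We show that there is $\nu_0=\nu_0(\gamma_*)$ such that, for $\gamma\le\gamma_*$ and $\nu<\nu_1<\nu_0$,
\[
(Q_{\gamma,\nu})\ \Longrightarrow\ (Q_{\gamma_1,\nu_1}),\qquad\gamma_1=\min(1.1\gamma,\gamma_*).
\]
Starting from Lemma \ref{lem:first}, finitely many such steps prove the lemma.

By \eqref{gain}, $e^{\sigma(x_1-\nu|t|)}F(t)$ is bounded in $L^2$ for $0\le\sigma\le\frac87\gamma$. So the right hand sides of \eqref{rpm} are holomorphic for $0<\sigma<\frac87\gamma$. We must extend $\widehat U(0,\cdot)$ across the band $|\xi_1|\le\nu/2$, for $0<\sigma<\gamma_2:=\min(1.12\gamma,\frac12(\gamma_*+\kappa))$.

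Let $T_j=T_0(1+c/2)^j$ and $n_j=\lfloor c'T_j\rfloor$, with $c$ as in \eqref{an} and $c'$ small. Choose a partition of unity $\sum_{j\ge0}\chi_j=1$ on $(-\infty,0]$ with $\chi_0$ compactly supported. For $j\ge1$ we require that $\chi_j$ is supported in $|s+T_j|\le cT_j$ and that $|\chi_j^{(l)}|\le(Cn_j/T_j)^l$ for $l\le n_j$. Such cutoffs are obtained by repeated convolution, see \cite[\S1.4]{H}. Set
\[
I_j=\int\chi_j(s)\,e^{\im\zeta^2s}e^{-\im s\Delta_{x'}}F(s)\,ds,\qquad|\xi_1|<\nu,\quad0<\sigma<\gamma_2 .
\]
Then $\|e^{\frac87\gamma x_1}I_j\|_2\le C_Ue^{C\nu T_j}$.

On the other hand, $|E+\omega|\ge\kappa^2-\gamma_2^2$, which is bounded below in terms of $\gamma_*$. Take the Fourier transform in $x'$, insert \eqref{an} and integrate by parts $n_j$ times in $s$. Each integration gains a factor $Cc'/|E+\omega|$. For $c'$ small this gives $\|I_j\|_2\le C_Ue^{-(c''-C\nu)T_j}$, with $c''>0$ depending only on $\gamma_*$.

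By H\"older's inequality, $\|e^{\sigma'x_1}I_j\|_2$ is exponentially small in $T_j$ for $0\le\sigma'\le1.13\gamma$, provided $\nu<\nu_0$. So the series $\sum_j\int_{-\infty}^0\chi_je^{\im Es}\widehat F(s,\zeta)ds$ converges locally uniformly in the band $|\xi_1|<\nu$. It continues the formula \eqref{rpm} with the minus sign.

Hence $\widehat U(0,\cdot)$ extends holomorphically to $0<\sigma<\gamma_2$. By \eqref{r0} so does $\widehat U(t,\cdot)$, and both formulas in \eqref{rpm} persist by analytic continuation. They give $L^2$ bounds on horizontal lines for $|\xi_1|\ge1$. So $e^{\gamma_1x_1}U(0)\in L^2$ by the Paley--Wiener theorem.

For $t\ge0$ use \eqref{rpm} where $\xi_1\ge\nu_1/2$, and \eqref{r0} elsewhere. This gives $\|e^{\gamma_1x_1}U(t)\|_2\le C_Ue^{\gamma_1\nu_1t}$. Negative times are symmetric.
\end{proof}

We recall an elementary fact. Let $g$ be holomorphic, with values in a Banach space, near a rectangle with horizontal sides at heights $\sigma_\pm$. Suppose that $\Re\zeta=\xi_0$ is an interior vertical line, at a fixed distance from the vertical sides. Then
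\begin{equation}\label{lev}
|\Re\zeta-\xi_0|^2\|g(\zeta)\|\le A\ \text{ on the rectangle}\quad\Longrightarrow\quad\|g\|\lesssim A
\end{equation}
away from the horizontal sides. To see this, apply the maximum principle to $(\zeta-\xi_0-\im\sigma_-)^2(\zeta-\xi_0-\im\sigma_+)^2g(\zeta)$.

\begin{lemma}\label{lem:third}
For $0\le\sigma\le\frac{36}{35}\kappa$ and all $t$,
\[
\big\|e^{\sigma(x_1-\Lambda_0(t))}\big(F(t)-e^{\im(\omega t+\vartheta)}f(\phi^y)\big)\big\|_{L^1\cap L^2}\lesssim\ep^{1/14}.
\]
\end{lemma}
\begin{proof}
Let $\gamma=\frac9{10}\kappa$, so that $\frac87\gamma=\frac{36}{35}\kappa$. For $L\ge0$ and small $\nu>0$ set
\[
\Lambda(t)=\Lambda_0(t)+\nu|t|+L,\qquad A_L=\sup_t\|e^{\gamma(x_1-\Lambda(t))}U(t)\|_2=e^{-\gamma L}A_0 .
\]
This is finite by Lemma \ref{lem:second}. The function $w=U-e^{\im(\omega t+\vartheta)}\phi^y$ is $O(\sqrt\ep)$ in $L^2$, and $O(\ep^{1/14})$ in $L^\infty$ by \eqref{int}. The difference in the statement is $O(\ep|VU|+(\phi^y)^2|w|+|w|^3)$. So \eqref{all} and \eqref{gain} give, for $0\le\sigma\le\frac87\gamma$,
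\begin{equation}\label{FF}
\big\|e^{\sigma(x_1-\Lambda)}\big(F-e^{\im(\omega t+\vartheta)}f(\phi^y)\big)\big\|_{L^1\cap L^2}\lesssim\ep^{1/14}(1+A_L)^{8/7}.
\end{equation}
In particular $\|e^{\sigma(x_1-\Lambda)}F\|_2\lesssim\mathsf B:=1+\ep^{1/14}(1+A_L)^{8/7}$.

Fix $t\ge0$; negative times are symmetric. Consider $g(\zeta)=e^{\im\zeta\Lambda(t)}\widehat U(t,\zeta)$ on the rectangle $|\xi_1|\le2$, $0.8\kappa\le\sigma\le0.95\kappa$. It is holomorphic there by Lemma \ref{lem:second}. Notice that $e^{\sigma(\Lambda_0(s)-\Lambda_0(t))}\lesssim\la s-t\ra$.

For $\xi_1>\nu/2$, \eqref{rpm} gives $\|g\|\lesssim\mathsf B|\xi_1-\nu/2|^{-2}$. For $\xi_1<\nu/2$, \eqref{r0} gives the same bound plus the term $e^{-\sigma L}\|\widehat U(0,\zeta)\|$. This term is $O(\mathsf B|\xi_1|^{-2})$ for $\xi_1\le-\nu$, by \eqref{rpm}. It is also at most $C_U$ on the whole rectangle, with $C_U$ independent of $\nu$ and $L$. Thus
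\[
|\xi_1-\nu/2|^2\|g(\zeta)\|\lesssim\mathsf B+\nu^2C_U .
\]
Take $\nu^2C_U\le1$. By \eqref{lev}, $\|g\|\lesssim\mathsf B$ for $\sigma=\gamma$ and $|\xi_1|\le1$. For $|\xi_1|\ge1$, \eqref{rpm} and Plancherel's theorem bound the $L^2$ norm of $g$ on the line $\sigma=\gamma$ by $C\mathsf B$. Altogether,
\[
A_L\le C+C\ep^{1/14}(1+A_L)^{8/7}\qquad\text{for all }L\ge0 .
\]
For $\ep$ small, $A_L$ therefore never equals $2C$. It is continuous in $L$ and tends to $0$, so $A_0<2C$. Insert this in \eqref{FF} with $L=0$, and let $\nu\to0$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:proof}

Suppose that there are threshold solutions $U_\ep$ with $(U_\ep)_+=0$ for a sequence $\ep\to0$. By \eqref{all}, along a subsequence and locally uniformly in $s$,
\[
y_\ep(s/\sqrt\ep)\to Y(s),\qquad\vartheta_\ep(s/\sqrt\ep)\to0,
\]
and $e^{\kappa|Y(s)|}\lesssim\la s\ra$. By \eqref{past}, $|Y|$ is strictly decreasing on $(-\infty,0]$. We now show that $Y$ is constant.

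For $\lambda\in\C$ with $\Re\lambda>0$ set
\[
\zeta=\im\kappa-\frac{\im\sqrt\ep\,\lambda}{2\kappa},\qquad\text{so that}\quad\zeta^2+\omega=\sqrt\ep\,\lambda+O(\ep|\lambda|^2).
\]
For $\lambda$ in a compact set and $\ep$ small we have $0<\Im\zeta<\kappa$, and $\Re\zeta$ has the sign of $\Im\lambda$. Let $m_\ep(\lambda)$ be the mean value of $\sqrt\ep\,\widehat U_\ep(0,\zeta)$ over $|\xi'|\le\ep$. It is holomorphic in $\lambda$ by Lemma \ref{lem:second}.

By Lemma \ref{lem:third}, for $t=s/\sqrt\ep$ and $|\xi'|\le\ep$,
\[
|\widehat F_\ep(t,\zeta)|\lesssim\la s\ra,\qquad e^{-\im\omega t}\widehat F_\ep(t,\zeta)\to\Gamma e^{\kappa Y_1(s)},\qquad\Gamma=\int e^{\kappa x_1}f(\phi)dx .
\]
We have $\Gamma\ne0$. Indeed, $\phi=-(-\Delta+\omega)^{-1}f(\phi)$ gives $4\pi|x|e^{\kappa|x|}\phi(x)\to-\Gamma$, and this limit is positive.

Formula \eqref{rpm} now holds for every $\nu>0$. It gives $|m_\ep(\lambda)|\lesssim|\Im\lambda|^{-2}$ on compact sets. By dominated convergence it also gives
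\begin{equation}\label{lim}
m_\ep(\lambda)\to\pm\im\Gamma\int_{\pm s>0}e^{\im\lambda s}e^{\kappa Y_1(s)}ds\qquad\text{for }\pm\Im\lambda>0 .
\end{equation}
By \eqref{lev} the $m_\ep$ are locally uniformly bounded in $\Re\lambda>0$. By Montel's theorem, the two functions in \eqref{lim} are restrictions of one function holomorphic in $\Re\lambda>0$. So their boundary values agree on $(0,\infty)$. In other words, the tempered distribution
\[
\int_\R e^{\im\lambda s}e^{\kappa Y_1(s)}ds
\]
vanishes for $\lambda>0$. Since $e^{\kappa Y_1}$ is real, it also vanishes for $\lambda<0$. Hence $e^{\kappa Y_1}$ is a polynomial.

The direction of $x_1$ was arbitrary, so $e^{-\kappa Y_1}$ is a polynomial too. The product of these two polynomials is $1$, so $Y_1$ is constant. This holds in every direction, and therefore $Y$ is constant. This contradiction proves Proposition \ref{prop:main}, and with it Theorems \ref{thm1} and \ref{thm2}. \qed

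\end{document}
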